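\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\Ec{\mathcal{E}}
\def\Pc{\mathcal{P}}
\def\eps{\varepsilon}
\def\om{\omega}
\def\1{\mathbf{1}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{An integral test for eternal solutions of the Boltzmann equation
via a tagged energy process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A conjecture of Villani asserts that Maxwellians are the only eternal
solutions of finite energy of the spatially homogeneous Boltzmann equation.
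We decide it for a class of cutoff kernels $\Phi(|v-v_*|)\,b(\cos\vartheta)$
with $\Phi$ positive and monotone. The conjecture fails if and only if
$\int^\infty \frac{dr}{r\Phi(r)}=\infty$ and
$\int^\infty \frac{dr}{r\Phi(r)^2}<\infty$, as happens for
$\Phi(r)=\log(e+r)$. In that case any two centred Maxwellians are joined,
from the colder to the hotter, by an eternal solution with constant energy
and bounded entropy. In all other cases, which include mollified soft
potentials, the conjecture holds for measure solutions, with no assumption
on the entropy or on higher moments. The proof follows one size-biased line
in the tree of collisions.
\end{abstract}

\section{Introduction}

Since Boltzmann's $H$-theorem, the spatially homogeneous equation
\begin{equation}\label{eq:B}
 \partial_t f = Q(f), \qquad f=f_t(v),\quad v\in\R^3,
\end{equation}
has been a basic model of irreversible evolution. A strong form of
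irreversibility was conjectured by Villani, see \cite{Villani}: a
nonnegative solution of finite energy which is \emph{eternal}, i.e. defined
for all $t\in\R$, should be a stationary Maxwellian. In other words, no
state out of equilibrium should have an infinite past.

Several cases are known. Cabannes \cite{Cabannes} proved the statement for a
semi-continuous model. For Maxwell molecules, Bobylev and Cercignani
\cite{BC} proved it for solutions with finite moments of all orders, and
they showed by self-similar examples that finiteness of the energy cannot be
dropped. For cutoff hard potentials, it follows from the convergence to
equilibrium of Lu and Mouhot \cite{LuMouhot}, which is uniform over measures
of given mass, momentum and energy. Conservation of energy has to be part of
the notion of solution here, since Lu and Wennberg \cite{LuWennberg}
constructed hard sphere solutions whose energy increases. To our knowledge,
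no non-Maxwellian eternal solution of constant finite energy has been found
for any positive collision kernel, and the conjecture has not been proved
for soft potentials with cutoff.

Our purpose is to show that the answer depends on the kernel, and to locate
the boundary exactly. Let $\Phi(r)$ be the collision rate at relative speed
$r$. For the class of kernels in Assumption \ref{assum:kernel} below,
non-Maxwellian eternal solutions exist if and only if
\begin{equation}\label{eq:test}
 \int_1^\infty\frac{dr}{r\,\Phi(r)}=\infty
 \qquad\mbox{and}\qquad
 \int_1^\infty\frac{dr}{r\,\Phi(r)^2}<\infty .
\end{equation}
Thus the conjecture is true for mollified soft potentials and for Maxwell
molecules, false in a logarithmic window above Maxwell molecules, and true
again beyond that window.

The argument is probabilistic. The use of collision trees for \eqref{eq:B}
goes back to Wild \cite{Wild} and McKean \cite{McKean}, and that of a tagged
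particle to Tanaka \cite{Tanaka}. We tag a unit of energy instead. A fast
particle shares its energy with a slow one, these two do the same, and so
on, and we follow one line of this tree chosen in proportion to the energy.
This is the size-biased spine of Lyons, Pemantle and Peres \cite{LPP}, or
the tagged fragment of Bertoin \cite{Bertoin}; the weight $1+|v|^2$ was used
by Fournier \cite{Fournier} in a tree expansion for hard potentials. At high
speed, the logarithm of the tagged energy is close to a decreasing random
walk which jumps at rate $\Phi$. The two integrals in \eqref{eq:test}
measure the mean and the variance of the time it needs to descend from
infinity. When the mean is infinite and the variance is finite, energy can
leave infinity at time $-\infty$ and still arrive at a prescribed finite
date. For one-dimensional linear Markov processes, phenomena of this kind
are known from the work of Cox \cite{Cox} on entrance laws and of R\"osler
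\cite{Rosler} on tail $\sigma$-fields.

\vspace{2mm}

We proceed in the following order. Section \ref{sec:test} introduces the
kernels and the tagged process, and states the main theorem. In Section
\ref{sec:tail} we estimate the energy carried by large velocities, and
construct the non-Maxwellian solutions. In Section \ref{sec:main} we prove a
uniform $L^p$ bound for solutions with an infinite past, and deduce the main
theorem. Section \ref{sec:examples} contains examples. The Appendix adapts
to our setting two classical facts about the entropy.

\section{An integral test for a class of Boltzmann equations}
\label{sec:test}

We first specify the equation and the notion of solution. We then attach a
jump process to every solution, and state the results.

\subsection{A class of collision kernels}

Let $d\sigma$ be the uniform probability on $\S^2$. For $v,v_*\in\R^3$ and
$\sigma\in\S^2$, set $z:=v-v_*$, $\hat z:=z/|z|$ (any unit vector if $z=0$)
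and
\[
 v':=\frac{v+v_*}{2}+\frac{|z|}{2}\sigma,\qquad
 v'_*:=\frac{v+v_*}{2}-\frac{|z|}{2}\sigma .
\]
We write $\br{v}:=(1+|v|^2)^{1/2}$, $B_R$ for the closed centred ball of
radius $R$, $|A|$ for the Lebesgue measure of $A$, and $\|\cdot\|$ for the
total variation norm. An absolutely continuous measure is identified with
its density. The collision operator is defined on measures by
\begin{align*}
 Q^+(g,h)(A)&:=\iiint \1_A(v')\,\Phi(|z|)\,b(\hat z\cdot\sigma)\,
 d\sigma\, g(dv)\,h(dv_*),\\
 Q(f)&:=Q^+(f,f)-\nu_f f,\qquad
 \nu_f(v):=\int\Phi(|z|)\,f(dv_*).
\end{align*}

\begin{Assumption}\label{assum:kernel}
{\rm (i)} The function $b:[-1,1]\to(0,\infty)$ is even and Lipschitz, and
$\frac12\int_{-1}^1 b=1$.

\noindent{\rm (ii)} The function $\Phi:[0,\infty)\to(0,\infty)$ is $C^1$ and
monotone, and $\limsup_{r\to\infty} r|\Phi'(r)|/\Phi(r)<2$.
\end{Assumption}

Replacing $b$ by its even part does not change $Q(f)$, so evenness is only a
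convention. It makes $Q^+$ symmetric. We fix $\kappa\in[1,2)$ larger than
the upper limit in (ii), and set
\[
 \delta:=1-\kappa/2\in(0,1/2].
\]
Then $(1+r)|\Phi'(r)|\le C\Phi(r)$, and
\begin{equation}\label{eq:ratio}
 \frac{\Phi(r)}{\Phi(r')}+\frac{\Phi(r')}{\Phi(r)}
 \le C\Big(\frac{1+r'}{1+r}\Big)^{\kappa},\qquad 0\le r\le r'.
\end{equation}
In particular,
\begin{equation}\label{eq:Peetre}
 c\br{v_*}^{-\kappa}\le\frac{\Phi(|z|)}{\Phi(|v|)}\le C\br{v_*}^{\kappa}
 \qquad\mbox{and}\qquad
 \Phi(|z|)\le C\big(\br{v}^\kappa+\br{v_*}^\kappa\big).
\end{equation}

For $\theta>0$, let $\Pc_\theta$ be the set of probability measures $f$ on
$\R^3$ with $\int v\,f(dv)=0$ and $\int|v|^2f(dv)=3\theta$. It contains the
Maxwellian $M_\theta(v):=(2\pi\theta)^{-3/2}e^{-|v|^2/(2\theta)}$.

\begin{Definition}\label{def:sol}
A solution of temperature $\theta$ on an interval $I$ is a measurable family
$(f_t)_{t\in I}$ in $\Pc_\theta$ such that $f_t-f_s=\int_s^tQ(f_r)\,dr$ for
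all $s\le t$ in $I$. It is ancient if $I=(-\infty,0]$, and eternal if
$I=\R$.
\end{Definition}

Mass, momentum and energy are thus conserved by definition. Up to a
translation in $v$ and a normalization of the mass, only the Dirac masses
are left out. By a theorem of Arkeryd \cite{Arkeryd}, valid for kernels
bounded by $C(\br{v}^\kappa+\br{v_*}^\kappa)$, every density in $\Pc_\theta$
with finite entropy and finite moments of all orders is the initial value of
a solution on $[0,\infty)$.

In this section and the next, the positive constants $c,C$ depend only on
$\Phi$, $b$ and $\theta$. Let $f$ be a solution and $\nu_t:=\nu_{f_t}$. By
\eqref{eq:Peetre} and H\"older's inequality,
\begin{equation}\label{eq:nu}
 c\,\Phi(|v|)\le\nu_t(v)\le C\,\Phi(|v|),\qquad
 \int\br{v}^\kappa h(dv)\le C\|h\|^\delta
 \quad\mbox{if } 0\le h\le f_s+f_t .
\end{equation}
Hence $t\mapsto f_t$ is $C$-Lipschitz and $t\mapsto Q(f_t)$ is continuous,
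both in total variation. Since $\nu_t$ is bounded on bounded sets, we also
have Duhamel's formula
\begin{equation}\label{eq:Duhamel}
 f_t=e^{-\int_s^t\nu_u du}f_s+\int_s^te^{-\int_r^t\nu_udu}\,Q^+(f_r,f_r)\,dr .
\end{equation}

\subsection{A tagged energy process}

Let $f$ be a solution of temperature $\theta$ on $I$. Its energy is
distributed over the velocities according to the probability measure
\[
 \mu_t(dv):=\frac{\br{v}^2}{1+3\theta}\,f_t(dv).
\]
We put a tag on one particle. Whenever the tagged particle collides, the tag
goes to one of the two outgoing particles, with probabilities proportional
to $\br{v'}^2$ and $\br{v'_*}^2$. Since $b$ is even, this gives the jump
kernel
\[
 K_t(v,A):=\iint\1_A(v')\,\frac{2\br{v'}^2}{\br{v}^2+\br{v_*}^2}\,
 \Phi(|z|)\,b(\hat z\cdot\sigma)\,d\sigma\,f_t(dv_*).
\]
Its total mass is $\nu_t(v)$, because
$\br{v'}^2+\br{v'_*}^2=\br{v}^2+\br{v_*}^2$. Let $V$ be the minimal Markov
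jump process with kernel $K_t$, and let $\P_{s,v}$ be its law when $V_s=v$.
We measure the energy on the logarithmic scale
\[
 X(v):=\log\br{v}^2\ge0,\qquad X_t:=X(V_t).
\]

\begin{Lemma}\label{lem:process}
For $s\le t$ in $I$, the process does not explode on $[s,t]$, and
$\sup_{s\le r\le t}X_r<\infty$ a.s. If $V_s$ has law $\mu_s$, then $V_t$ has
law $\mu_t$.
\end{Lemma}

\begin{proof}
We have $X(v')-X(v)\le\log(1+\br{v_*}^2/\br{v}^2)$. By \eqref{eq:Peetre},
the product of the right-hand side with $\Phi(|z|)$ is at most
$C\br{v_*}^2$. The sum of the upward jumps of $X$ on $[s,t]$ therefore has
expectation at most $C(t-s)$. So the path stays in a bounded set. The jump
rate is bounded there, and there is no explosion.

Exchanging $v$ and $v_*$ leaves $v'$ and $\Phi b$ unchanged. By
symmetrization,
\[
 \int\mu_r(dv)K_r(v,A)=\frac1{1+3\theta}\int_A\br{v}^2\,Q^+(f_r,f_r)(dv).
\]
Thus \eqref{eq:Duhamel} reads
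$\mu_t=e^{-\int_s^t\nu_udu}\mu_s+\int_s^te^{-\int_r^t\nu_udu}(\mu_rK_r)\,dr$.
Iterating this identity, we see that $\mu_t$ dominates the law of $V_t$
restricted to the paths with at most $n$ jumps, for every $n$. Hence it
dominates the law of $V_t$, and both are probability measures.
\end{proof}

For $x\ge0$, let $a(x):=\Phi(\sqrt{e^x-1})$, so that $a(X(v))=\Phi(|v|)$. By
\eqref{eq:ratio},
\begin{equation}\label{eq:a}
 a(x)\le Ce^{\kappa|x-y|/2}a(y),\qquad x,y\ge0 .
\end{equation}
Let $\xi>0$ be a random variable such that $e^{-\xi}$ has density
$2u\,b(2u-1)$ on $(0,1)$. It satisfies $\P(\xi>y)\le Ce^{-2y}$. We shall see
that at a high level $x$, the process $X_t$ approximately jumps by $-\xi$ at
rate $a(x)$. The corresponding travel time is
\[
 \Theta(x):=\frac1m\int_0^x\frac{dy}{a(y)},\qquad\mbox{where } m:=\E[\xi].
\]

\subsection{The integral test for eternal solutions}

Since $\Phi$ is monotone, exactly one of the following conditions holds:
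\begin{itemize}
\item[$(\Phi1)$] $\int_1^\infty\frac{dr}{r\Phi(r)^2}=\infty$, or equivalently
 $\int_0^\infty a^{-2}=\infty$;
\item[$(\Phi2)$] $\int_1^\infty\frac{dr}{r\Phi(r)}<\infty$, or equivalently
 $\int_0^\infty a^{-1}<\infty$;
\item[$(\Phi3)$] condition \eqref{eq:test}, or equivalently
 $\int_0^\infty a^{-1}=\infty$ and $\int_0^\infty a^{-2}<\infty$.
\end{itemize}
They determine where the energy can be in the remote past.

\begin{Proposition}\label{prop:tight}
Let Assumption \ref{assum:kernel} hold, together with $(\Phi1)$ or
$(\Phi2)$. Then every ancient solution satisfies
$\sup_{t\le0}\mu_t(X>L)\to0$ as $L\to\infty$.
\end{Proposition}

\begin{Proposition}\label{prop:exist}
Let Assumption \ref{assum:kernel} and $(\Phi3)$ hold. Let
$0<\theta_-<\theta$, and define $q$ by $1-q=(1+3\theta_-)/(1+3\theta)$. There
exist an eternal solution of temperature $\theta$ and a function $\eta$,
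with $\eta(L)\to0$ as $L\to\infty$, such that for all $L\ge0$,
\begin{align}
 \mu_t(X>L)&\le q+\eta(L) &&\mbox{for all } t\in\R,\label{eq:ex1}\\
 \mu_t(X\ge L)&\ge q-\eta(L) &&\mbox{for } t\le-\Theta(L)-1,\label{eq:ex2}\\
 \mu_t(X>L)&\le \eta(L) &&\mbox{for } t\ge-\Theta(L)+1.\label{eq:ex3}
\end{align}
\end{Proposition}

Both propositions are proved in Section \ref{sec:tail}. They lead to our
main result, in which $H(f):=\int f\log f\,dv$.

\begin{Theorem}\label{theo:main}
Let Assumption \ref{assum:kernel} hold, and let $\theta>0$.

\noindent{\rm (i)} If \eqref{eq:test} fails, then every ancient solution of
temperature $\theta$, and hence every eternal one, is identically equal to
$M_\theta$.

\noindent{\rm (ii)} If \eqref{eq:test} holds, then for every
$\theta_-\in(0,\theta)$ there is an eternal solution of temperature $\theta$
such that
\[
 \lim_{t\to-\infty}\|f_t-M_{\theta_-}\|=0
 \qquad\mbox{and}\qquad
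 \lim_{t\to+\infty}\|f_t-M_{\theta}\|=0 .
\]
Moreover, $\sup_{t\in\R}\|f_t\|_{L^p}<\infty$ for some $p>1$, and
$t\mapsto H(f_t)$ is bounded and nonincreasing.
\end{Theorem}

The proof is given in Section \ref{sec:main}.

\begin{Remark}
The solution in {\rm (ii)} has energy exactly $3\theta$ at every finite
time. The excess $3(\theta-\theta_-)$ is lost only in the limit
$t\to-\infty$, where it is carried by a vanishing mass of faster and faster
particles.
\end{Remark}

\begin{Remark}
The kernels satisfying \eqref{eq:test} are not power laws, so {\rm (ii)}
does not refute the conjecture for inverse power forces. Assumption
\ref{assum:kernel} also excludes kernels without angular cutoff, kernels
singular at $z=0$, and the decay $\Phi(r)=(1+r)^\gamma$ with $\gamma\le-2$.
We make no claim about those.
\end{Remark}

\section{The energy at large velocities}
\label{sec:tail}

In this section we prove Propositions \ref{prop:tight} and \ref{prop:exist}.
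We compare the tagged process with a random walk, uniformly over all
solutions of temperature $\theta$, and then study the passage times of the
walk.

\subsection{Some estimates of the tagged process}

\begin{Lemma}\label{lem:kernel}
Let $x=X(v)$, and let $k_t(v,\cdot)$ be the image of $K_t(v,\cdot)$ under
$X$. Then
\[
 \big\|k_t(v,\cdot)-a(x)\,\P(x-\xi\in\cdot)\big\|\le C\,a(x)\,e^{-\delta x}.
\]
\end{Lemma}

\begin{proof}
By \eqref{eq:nu}, we may assume $|v|\ge4$. Write both measures as integrals
with respect to $f_t(dv_*)$. By \eqref{eq:Peetre}, the region $|v_*|>|v|/2$
contributes at most $C\Phi(|v|)|v|^{\kappa-2}\le Ca(x)e^{-\delta x}$ to each
of them.

Fix $v_*$ with $|v_*|\le|v|/2$. Put $\eps:=\br{v_*}/|v|\le1$,
$w:=(v+v_*)/2$ and $u:=\sigma\cdot w/|w|$. Under $d\sigma$, the variable $u$
is uniform on $[-1,1]$. We have
\[
 \frac{\br{v'}^2}{\br{v}^2}=\alpha+\beta u,\qquad
 \alpha:=\frac{\br{v}^2+\br{v_*}^2}{2\br{v}^2},\qquad
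 \beta:=\frac{|z||w|}{\br{v}^2}.
\]
Both $\alpha$ and $\beta$ are equal to $\frac12+O(\eps)$, and are at least
$\frac1{16}$. Moreover $|\hat z-w/|w||\le C\eps$ and
$\Phi(|z|)=a(x)(1+O(\eps))$. Therefore
\[
 \frac{2\br{v'}^2}{\br{v}^2+\br{v_*}^2}\,\Phi(|z|)\,b(\hat z\cdot\sigma)
 =a(x)\big((1+u)\,b(u)+O(\eps)\big).
\]
The probability density $\frac12(1+u)b(u)\1_{[-1,1]}(u)$ has bounded
variation. Its images under $u\mapsto\alpha+\beta u$ and $u\mapsto(1+u)/2$
thus differ by $O(\eps)$ in total variation. The second image is the law of
$e^{-\xi}$. Finally, $\int\eps\,f_t(dv_*)\le C/|v|\le Ce^{-\delta x}$.
\end{proof}

The next estimate says that energy which has come down does not go back up,
however long one waits.

\begin{Lemma}\label{lem:noreturn}
If $X(v)\le L$, then $\P_{s,v}(X_t>L)\le Ce^{-\delta L}$ for all $t\ge s$ in
$I$.
\end{Lemma}

\begin{proof}
We claim that for all $y$ larger than some constant $L_0\ge1$,
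\begin{align}
 K_t(v,\{X\le y\})&\ge c\,a(y) &&\mbox{if } y<X(v)\le y+1,\label{eq:down}\\
 K_t(v,\{X> y\})&\le C a(y)e^{-\delta y} &&\mbox{if } X(v)\le y.\label{eq:up}
\end{align}
Since $\xi>0$ and $\P(\xi>1)>0$, Lemma \ref{lem:kernel} and \eqref{eq:a}
give \eqref{eq:down}, and also \eqref{eq:up} when $X(v)\ge y-1$. If
$X(v)<y-1$, a jump above $y$ requires
$\br{v_*}^2\ge(e-1)e^{y-1}\ge(e-1)\br{v}^2$. Then $|z|$ is comparable to
$\br{v_*}$, and \eqref{eq:ratio} yields
$\Phi(|z|)\le Ca(y)\br{v_*}^2e^{-y}$. Integrating in $v_*$, we obtain
\eqref{eq:up}.

It is enough to treat $L\ge L_0$. For $j\ge0$, set
$T_j(t):=\P_{s,v}(X_t>L+j)$. By the forward equation and the claim,
\[
 T_j'\le a(L+j)\big(Ce^{-\delta(L+j)}-c\,(T_j-T_{j+1})\big).
\]
Let $C_1:=C/(c(1-e^{-\delta}))$ and $u_j:=T_j-C_1e^{-\delta(L+j)}$. Then
\[
 u_j'\le c\,a(L+j)\,(u_{j+1}-u_j),\qquad u_j(s)<0 .
\]
It follows that $\sup_{[s,t]}u_j^+\le\sup_{[s,t]}u_{j+1}^+$ for every $j$.
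On the other hand,
$\sup_{[s,t]}u_j^+\le\P_{s,v}(\sup_{s\le r\le t}X_r>L+j)$, which tends to
$0$ as $j\to\infty$ by Lemma \ref{lem:process}. Hence $u_0\le0$.
\end{proof}

For the process started at time $s$, let
$\tau_L:=\inf\{t\in I:t\ge s,\ X_t\le L\}$, with $\inf\emptyset=\infty$. By
the strong Markov property and Lemma \ref{lem:noreturn}, for any initial
law,
\begin{equation}\label{eq:sandwich}
 \P(\tau_L>t)\le\P(X_t>L)\le\P(\tau_L>t)+Ce^{-\delta L}.
\end{equation}

Let $(\xi_k)_{k\ge0}$ be copies of $\xi$ and $(\Ec_k)_{k\ge0}$ be standard
exponential variables, all independent. For $x>L\ge0$, define
\begin{gather*}
 Y_0:=x,\qquad Y_{k+1}:=Y_k-\xi_k,\qquad N:=\min\{k:Y_k\le L\},\\
 \zeta_{x,L}:=\sum_{k<N}\frac{\Ec_k}{a(Y_k)}.
\end{gather*}
The expected number of visits of $(Y_k)$ to an interval of length one is
bounded by a constant. Using \eqref{eq:a}, we deduce that
\begin{equation}\label{eq:renewal}
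 \E\sum_{k<N}\psi(Y_k)\le C\int_L^\infty\psi(y)\,dy
 \qquad\mbox{for }\psi(y)=e^{-\delta y},\ a(y)^{-1}\mbox{ or }a(y)^{-2}.
\end{equation}

\begin{Lemma}\label{lem:coupling}
If $x=X(v)>L\ge0$, then for every Borel set $J\subset I$,
\[
 \big|\P_{s,v}(\tau_L\in J)-\P(s+\zeta_{x,L}\in J)\big|\le Ce^{-\delta L}.
\]
\end{Lemma}

\begin{proof}
Let $(Z_t)_{t\ge s}$ start from $x$, jump by $-\xi$ at rate $a(Z_t)$, and
stop on entering $(-\infty,L]$. It stops at a time distributed as
$s+\zeta_{x,L}$. We couple $V$ and $Z$. As long as $X_t=Z_t>L$, they jump
together according to the minimum of the two measures in Lemma
\ref{lem:kernel}. The remaining jumps are made separately, and have total
rate at most $Ca(Z_t)e^{-\delta Z_t}$. The probability that one of them
occurs by the time $Z$ stops is at most
$C\,\E\sum_{k<N}e^{-\delta Y_k}$. We conclude by \eqref{eq:renewal}.
\end{proof}

\begin{Lemma}\label{lem:zeta}
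{\rm (i)} Under $(\Phi1)$, for all $L\ge0$ and $\ell>0$,
\[
 \lim_{x\to\infty}\ \sup_{r\in\R}\ \P\big(\zeta_{x,L}\in[r,r+\ell]\big)=0 .
\]
{\rm (ii)} Under $(\Phi2)$, we have $\E[\zeta_{x,L}]\le C$ for all $x>L\ge0$.

\noindent{\rm (iii)} Under $(\Phi3)$,
\[
 \eta_0(L):=\sup_{x>L}\E\big|\zeta_{x,L}-\Theta(x)+\Theta(L)\big|
 \longrightarrow0\qquad\mbox{as }L\to\infty .
\]
\end{Lemma}

\begin{proof}
(i) For $k<N$, let $S_k:=\sum_{j\le k}a(Y_j)^{-2}$, and let $S:=S_{N-1}$. By
\eqref{eq:a},
\[
 \int_L^xa^{-2}\le C\sum_{k<N}a(Y_k)^{-2}\,\xi_ke^{\kappa\xi_k}.
\]
On the event $\{S\le A\}$ we may insert the factor $\1_{\{S_k\le A\}}$ in
the sum. Now $\xi_k$ is independent of $(Y_0,\dots,Y_k)$, and
$\E[\xi e^{\kappa\xi}]<\infty$ because $\kappa<2$. Taking expectations, we
get $\P(S\le A)\int_L^xa^{-2}\le CA$. So $S\to\infty$ in probability as
$x\to\infty$.

Given $(Y_k)$, the characteristic function of $\zeta_{x,L}$ at $\lambda$ has
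modulus
\[
 \prod_{k<N}\big(1+\lambda^2a(Y_k)^{-2}\big)^{-1/2}\le(1+\lambda^2S)^{-1/2}.
\]
By Esseen's inequality \cite{Esseen}, a law with characteristic function
$\phi$ gives mass at most $C\ell\int_{-1/\ell}^{1/\ell}|\phi|$ to any
interval of length $\ell$. Hence
\[
 \sup_r\P\big(\zeta_{x,L}\in[r,r+\ell]\big)
 \le C\ell\;\E\int_{-1/\ell}^{1/\ell}(1+\lambda^2S)^{-1/2}d\lambda
 \longrightarrow0 .
\]

(ii) This is \eqref{eq:renewal} with $\psi=a^{-1}$.

(iii) Under $(\Phi3)$, the function $a$ increases to infinity. Set
$g(y):=1/a(y\vee L)$, which is nonincreasing on $\R$. Computing
$\int_{Y_N}^xg$ in two ways, we obtain
\begin{align*}
 m\big(\zeta_{x,L}-\Theta(x)+\Theta(L)\big)
 ={}&\sum_{k<N}g(Y_k)(m\Ec_k-\xi_k)+g(L)(L-Y_N)\\
 &-\sum_{k<N}\int_{Y_{k+1}}^{Y_k}\big(g(y)-g(Y_k)\big)dy .
\end{align*}
The first sum is a sum of martingale increments. By \eqref{eq:renewal}, its
second moment is at most $C\int_L^\infty a^{-2}$.

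For $y<x$, let $\Xi(y)$ be the step $\xi_k$ such that $Y_{k+1}\le y<Y_k$.
The bound on the number of visits gives
$\E[\Xi(y)]\le C\sum_{j\ge0}\E[\xi\1_{\{\xi\ge j\}}]\le C$. We have
$0\le L-Y_N\le\Xi(L)$, and the last sum lies between $0$ and
\[
 \sum_{k<N}\xi_k\big(g(Y_{k+1})-g(Y_k)\big)=\int_L^x|g'(y)|\,\Xi(y)\,dy .
\]
Altogether, $\eta_0(L)\le C(\int_L^\infty a^{-2})^{1/2}+C/a(L)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:tight}}

Let $s<t<0$, and start $V$ at time $s$ with law $\mu_s$. By Lemma
\ref{lem:process}, $V_t$ has law $\mu_t$. The single time $t=0$ may be
ignored in the supremum.

(i) Assume $(\Phi2)$. By \eqref{eq:sandwich}, Lemma \ref{lem:coupling} and
Lemma \ref{lem:zeta} (ii),
\[
 \mu_t(X>L)\le\frac{C}{t-s}+Ce^{-\delta L}.
\]
It suffices to let $s\to-\infty$.

(ii) Assume $(\Phi1)$. Set $\Gamma(L):=\sup_{t<0}\mu_t(X>L)$ and
$\Gamma_\infty:=\lim_{L\to\infty}\Gamma(L)$. By \eqref{eq:sandwich},
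$\mu_t(X>R)\le\mu_s(X>R)+Ce^{-\delta R}$ whenever $s<t$. Therefore
\begin{equation}\label{eq:liminf}
 \liminf_{s\to-\infty}\mu_s(X>R)\ge\Gamma(R)-Ce^{-\delta R}.
\end{equation}
For $R>L$, we have the inclusion
\[
 \{\tau_L>t\}\subset\{L<X_s\le R\}\cup\{X_s>R,\ t<\tau_L\le0\}\cup\{X_0>L\}.
\]
Together with \eqref{eq:sandwich} and Lemma \ref{lem:coupling}, it yields
\begin{align*}
 \mu_t(X>L)\le{}&\Gamma(L)-\mu_s(X>R)
 +\sup_{x>R}\ \sup_r\ \P\big(\zeta_{x,L}\in[r,r+|t|]\big)\\
 &+\mu_0(X>L)+Ce^{-\delta L}.
\end{align*}
Let $s\to-\infty$ and then $R\to\infty$. By \eqref{eq:liminf} and Lemma
\ref{lem:zeta} (i),
\[
 \mu_t(X>L)\le\Gamma(L)-\Gamma_\infty+\mu_0(X>L)+Ce^{-\delta L}.
\]
Taking the supremum over $t$, we find
$\Gamma_\infty\le\mu_0(X>L)+Ce^{-\delta L}$ for every $L$. Hence
$\Gamma_\infty=0$. \qed

\subsection{Proof of Proposition \ref{prop:exist}}

(i) Let $g_n$ be the uniform probability density on the shell
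$\{n<X<n+1\}$. For $n$ large, there is a unique $\eps_n\in(0,1)$ such that
$(1-\eps_n)M_{\theta_-}+\eps_ng_n\in\Pc_\theta$, and $\eps_n\to0$. Let $f^n$
be a solution on $[s_n,\infty)$ with this value at time
\[
 s_n:=-\Theta(n).
\]
By $(\Phi3)$, $s_n\to-\infty$ and $\Theta(n+1)-\Theta(n)\to0$. The initial
law of the tagged process is
\[
 \mu^n_{s_n}=(1-q_n)\,\mu^-+q_n\,\gamma_n,\qquad
 \mu^-:=\frac{\br{v}^2M_{\theta_-}}{1+3\theta_-},
\]
where $q_n\to q$ and $\gamma_n$ is a probability measure on the shell.

Fix $L$. For the process started from $\mu^-$, \eqref{eq:sandwich} gives
\[
 \P(X_t>L)\le\mu^-(X>L)+Ce^{-\delta L}\qquad\mbox{for all }t\ge s_n .
\]
Next let $n>L$ be so large that $\Theta(n+1)-\Theta(n)\le\frac12$. For the
process started from $\gamma_n$, Lemmas \ref{lem:coupling} and
\ref{lem:zeta} (iii) give
\[
 \P\big(|\tau_L+\Theta(L)|\ge1\big)\le2\eta_0(L)+Ce^{-\delta L}.
\]
Set $\eta(L):=\mu^-(X>L)+2\eta_0(L)+C'e^{-\delta L}$, with $C'$ large
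enough. By \eqref{eq:sandwich} again, there is $n(L)$ such that $\mu^n_t$
satisfies \eqref{eq:ex1}--\eqref{eq:ex3} for all $n\ge n(L)$ and $t\ge s_n$.

(ii) The maps $t\mapsto f^n_t$ are uniformly Lipschitz, and their values
form a tight family. Along a subsequence, $f^n_t$ converges weakly to a
probability measure $f_t$ for every $t\in\R$.

Fix $t$. Since $\Theta(L)\to\infty$, the bound \eqref{eq:ex3} applies for
all large $L$, and $\limsup_n\mu^n_t(X>L)\le\eta(L)$. Thus $|v|^2$ is
uniformly integrable under $(f^n_t)_n$. It follows that $f_t\in\Pc_\theta$
and that $\mu^n_t\to\mu_t$ weakly. As $\{X>L\}$ is open and $\{X\ge L\}$ is
closed, \eqref{eq:ex1}--\eqref{eq:ex3} pass to the limit.

Finally, for bounded continuous $\varphi$, the function
\[
 (v,v_*)\longmapsto
 \Phi(|z|)\int\big(\varphi(v')-\varphi(v)\big)\,b(\hat z\cdot\sigma)\,d\sigma
\]
is continuous and has growth of order at most $\kappa<2$. Hence
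$\int\varphi\,dQ(f^n_r)\to\int\varphi\,dQ(f_r)$ for every $r$, boundedly,
and $f$ is an eternal solution. \qed

\section{The rigidity and existence results}
\label{sec:main}

We now prove Theorem \ref{theo:main}. The limits as $t\to\pm\infty$ will be
identified by the $H$-theorem. This requires a bound on the entropy which is
uniform in time, whereas our solutions are a priori only measures, and a
cutoff equation has no instantaneous smoothing. We obtain the bound from the
infinite past.

\subsection{Regularity of ancient solutions}

We call a solution on $I$ \emph{nondegenerate} if
\[
 \inf_{t\in I}\int_{B_R}|v|^2f_t(dv)>0\qquad\mbox{for some }R .
\]
From now on, constants may depend on the solution. We denote by $Q_0^+$ the
operator $Q^+$ for $\Phi\equiv b\equiv1$, and write
$[g,h]:=\iint\Phi(|z|)\,g(dv)h(dv_*)$. The use of the iterated gain term
below is in the spirit of Abrahamsson \cite{Abrahamsson} and of Lu and
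Mouhot \cite{LuMouhot}, who treat hard potentials.

\begin{Lemma}\label{lem:gain}
Let $f\in\Pc_\theta$, and let $0\le g\le f$ have a density bounded by
$\lambda$. Then $Q^+(g,f)(A)\le C(\lambda|A|)^{\delta/2}$ for every Borel
set $A$.
\end{Lemma}

\begin{proof}
We may assume $\eps:=(\lambda|A|)^{1/2}\in(0,1]$. Let $R:=\eps^{-1/2}$. The
pairs with $|v|\vee|v_*|>R$ contribute at most $CR^{\kappa-2}$. For the
other pairs $\Phi b\le CR^\kappa$, so the directions with
$1+\hat z\cdot\sigma<\eps$ contribute at most $CR^\kappa\eps$.

For fixed $v_*$ and $\sigma$, the map $z\mapsto y:=v'-v_*=(z+|z|\sigma)/2$
has Jacobian $(1+\hat z\cdot\sigma)/8$. It is injective where this is
positive, since $|z|=|y|^2/(y\cdot\sigma)$ there. The remaining contribution
is thus at most $CR^\kappa\lambda|A|/\eps$. All three bounds are equal to
$C\eps^\delta$.
\end{proof}

\begin{Proposition}\label{prop:Lp}
A nondegenerate ancient or eternal solution consists of densities, and
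$\sup_{t\in I}\|f_t\|_{L^p}<\infty$ for some $p>1$.
\end{Proposition}

\begin{proof}
For $\lambda>0$, let $(f_t-\lambda)^+$ be the positive part of the measure
$f_t-\lambda\,dv$, and set
\[
 \om_t(\lambda):=\|(f_t-\lambda)^+\|=\max_A\big(f_t(A)-\lambda|A|\big),
 \qquad \om(\lambda):=\sup_{t\in I}\om_t(\lambda).
\]
A maximizing set satisfies $|A|\le1/\lambda$. The function $\om$ is
nonincreasing; let $\om_\infty$ be its limit at infinity. If
$h=(f_t-\lambda)^+$ and $g=f_t-h$, then
$Q^+(f_t,f_t)=Q^+(h,h)+Q^+(g,f_t+h)$. Lemma \ref{lem:gain} gives
\begin{equation}\label{eq:split}
 Q^+(f_t,f_t)(A)\le[h,h]+C(\lambda|A|)^{\delta/2}.
\end{equation}

(i) We first prove that $\om_\infty<1$. A weak limit of measures $f_t$ has
mean zero and, by nondegeneracy, is not the Dirac mass at $0$. So it is not
a Dirac mass. By tightness, there is $R$ such that
\begin{equation}\label{eq:pairs}
 (f_t\otimes f_t)\big(|v|,|v_*|<R,\ |z|>1/R\big)\ge1/R
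 \qquad\mbox{for all }t\in I .
\end{equation}
On the other hand, \eqref{eq:Duhamel} and the positivity of $\Phi$ and $b$
imply
\begin{equation}\label{eq:lower}
 f_t\ge c\int_{t-1}^tQ_0^+\big(\1_{B_{2R}}f_s,\1_{B_{2R}}f_s\big)\,ds .
\end{equation}
By \eqref{eq:pairs} and \eqref{eq:lower}, $f_t\ge c\,\pi_t$, where $\pi_t$
is a mixture of uniform probabilities on spheres contained in $B_{2R}$ and
of radius at least $1/(2R)$. Its Fourier transform satisfies
$|\hat\pi_t(k)|\le2R/|k|$.

Put $k^\pm:=(k\pm|k|\sigma)/2$, so that
$|k^+||k^-|=\frac12|k|\,|k\times\sigma|$. Bobylev's identity (see
\cite{Villani}) states that the Fourier transform of $Q_0^+(\pi_s,\pi_s)$ at
$k$ is $\int\hat\pi_s(k^+)\hat\pi_s(k^-)\,d\sigma$. This is bounded by
$\min(1,C|k|^{-2})$, which belongs to $L^2(\R^3)$. Using \eqref{eq:lower} a
second time, we get $f_t\ge c\,u_t$, where $u_t$ is a probability density
with $\|u_t\|_{L^2}^2\le C$. Hence $1-\om_t(\lambda)\ge c(1-C/\lambda)$ for
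all $t$, and $\om_\infty<1$.

(ii) We next prove that $\om_\infty=0$. Suppose that $0<\om_\infty<1$. By
Chebyshev's inequality and the positivity of $\Phi$, there is $c_0>0$ such
that $[\tilde h,g]\ge3c_0$ whenever
\[
 0\le\tilde h\le f_t,\quad 0\le g\le f_t,\qquad
 \|\tilde h\|\ge\om_\infty/2,\quad\|g\|\ge(1-\om_\infty)/2 .
\]
Let $0<\eps<\frac12\min(\om_\infty,1-\om_\infty)$. Take $\lambda_0$ with
$\om(\lambda_0)\le\om_\infty+\eps$, and let $\lambda>\lambda_0$.

The function $t\mapsto\om_t(\lambda)$ is Lipschitz. Let $t$ be a point of
differentiability, and let $A$ be a maximizing set at time $t$. For $s<t$ we
have $\om_t(\lambda)-\om_s(\lambda)\le f_t(A)-f_s(A)$, whence
$\partial_t\om_t(\lambda)\le Q(f_t)(A)$. Set
\[
 h:=(f_t-\lambda_0)^+,\qquad g:=f_t-h,\qquad\tilde h:=(f_t-\lambda)^+ .
\]
Then $\tilde h\le h$ and $\tilde h\le\1_Af_t$. By \eqref{eq:split},
\begin{align*}
 \partial_t\om_t(\lambda)
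 &\le[h,h]-[\tilde h,f_t]+C(\lambda_0/\lambda)^{\delta/2}\\
 &=[h-\tilde h,h]-[\tilde h,g]+C(\lambda_0/\lambda)^{\delta/2}.
\end{align*}
If $\om_t(\lambda)>\om_\infty-\eps$, then $\|h-\tilde h\|\le2\eps$. By
\eqref{eq:Peetre} and \eqref{eq:nu}, the right-hand side is then at most
$C\eps^\delta-3c_0+C(\lambda_0/\lambda)^{\delta/2}$. Choose first $\eps$
small and then $\lambda$ large, so that this is at most $-c_0$.

If $\om_t(\lambda)$ exceeded $\om_\infty-\eps$ at some time, it would
therefore grow at least linearly backwards in time from there on. This is
impossible, as $\om_t(\lambda)\le1$. So $\om(\lambda)\le\om_\infty-\eps$,
which contradicts the definition of $\om_\infty$.

(iii) We finally obtain a rate. Suppose that $\om(\lambda)\le y$ with
$y\in(0,1)$, and let $|A|\le y^{4/\delta}/\lambda$. Letting $s\to-\infty$ in
\eqref{eq:Duhamel} on the set $A\cap B_R$, and using \eqref{eq:nu} and
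\eqref{eq:split}, we have for $R\ge1$
\[
 f_t(A)\le\frac{3\theta}{R^2}+\frac{C}{\min_{[0,R]}\Phi}
 \Big(\sup_{r\in I}\big[(f_r-\lambda)^+,(f_r-\lambda)^+\big]+y^2\Big).
\]
If $\Phi$ is nonincreasing, it is bounded and the last term is at most
$CR^\kappa y^2$. If $\Phi$ is nondecreasing, the last term is at most
$Cy^{1+\delta}$, by \eqref{eq:Peetre} and \eqref{eq:nu}. With
$R:=y^{-2/(2+\kappa)}$ we get $f_t(A)\le Cy^{1+\delta/2}$ in both cases.
Hence there is $y_0\in(0,1)$ such that, for $0<y\le y_0$,
\[
 \om(\lambda)\le y\quad\Longrightarrow\quad
 \om\big(\lambda y^{-4/\delta}\big)\le y^{1+\delta/4}.
\]
By (ii), there is $\lambda_0$ with $\om(\lambda_0)\le y_0$. Define
$y_{j+1}:=y_j^{1+\delta/4}$ and $\lambda_{j+1}:=\lambda_jy_j^{-4/\delta}$.
Then $\om(\lambda_j)\le y_j$, and $\lambda_jy_j^{16/\delta^2}$ does not
depend on $j$. By monotonicity, $\om(\lambda)\le C\lambda^{-\rho}$ with
$\rho:=\delta^2/(16+4\delta)$. In particular $f_t$ has no singular part, and
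\[
 \int f_t^p\,dv=p(p-1)\int_0^\infty\lambda^{p-2}\om_t(\lambda)\,d\lambda
\]
is bounded in $t$ for $1<p<1+\rho$.
\end{proof}

Once this bound is available, the next statement follows from classical
entropy arguments. We give them in the Appendix.

\begin{Proposition}\label{prop:H}
Let $f$ be an ancient or eternal solution of temperature $\theta$ which is
bounded in $L^p$ for some $p>1$.

\noindent{\rm (i)} The function $t\mapsto H(f_t)$ is bounded and
nonincreasing.

\noindent{\rm (ii)} Every sequence $(t_n)$ in $I$ with $|t_n|\to\infty$ has
a subsequence along which $\|f_{t_n}-M_{\theta'}\|\to0$ and
$H(f_{t_n})\to H(M_{\theta'})$, for some $\theta'\in(0,\theta]$.
\end{Proposition}

\subsection{Proof of Theorem \ref{theo:main}}

If $\|f_{t_n}-M_{\theta'}\|\to0$, then $\theta'$ is determined by
\begin{equation}\label{eq:temp}
 \frac{1+3\theta'}{1+3\theta}
 =\lim_{L\to\infty}\ \lim_{n\to\infty}\mu_{t_n}(X\le L).
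\end{equation}

(i) Suppose that \eqref{eq:test} fails, so that $(\Phi1)$ or $(\Phi2)$
holds. Let $f$ be an ancient solution. By Proposition \ref{prop:tight}, it
is nondegenerate. Propositions \ref{prop:Lp} and \ref{prop:H} provide a
sequence $t_n\to-\infty$ along which $f_{t_n}\to M_{\theta'}$, with
convergence of the entropy. By \eqref{eq:temp} and Proposition
\ref{prop:tight}, $\theta'=\theta$. Since $H(f_t)$ is nonincreasing, we have
$H(f_t)\le H(M_\theta)$ for all $t$. As $f_t\in\Pc_\theta$, this means
\[
 \int f_t\log\frac{f_t}{M_\theta}\,dv=H(f_t)-H(M_\theta)\le0,
\]
and so $f_t=M_\theta$. For an eternal solution, we apply this to its time
translates.

(ii) Suppose that \eqref{eq:test} holds, and let $f$ be the solution given
by Proposition \ref{prop:exist}. By \eqref{eq:ex1}, for all $t$,
\[
 \int_{\{X\le L\}}|v|^2f_t(dv)\ge(1+3\theta)\big(1-q-\eta(L)\big)-1
 =3\theta_--(1+3\theta)\eta(L).
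\]
Taking $L$ large, we see that $f$ is nondegenerate. Propositions
\ref{prop:Lp} and \ref{prop:H} give the $L^p$ bound and the statement on the
entropy. They also show that every sequence $t_n\to\pm\infty$ has a
subsequence along which $f_{t_n}$ converges to some $M_{\theta'}$.

If $t_n\to-\infty$, the right-hand side of \eqref{eq:temp} is $1-q$ by
\eqref{eq:ex1} and \eqref{eq:ex2}, so $\theta'=\theta_-$. If
$t_n\to+\infty$, it is $1$ by \eqref{eq:ex3}, so $\theta'=\theta$. The
limits do not depend on the subsequence, and the proof is complete. \qed

\section{Examples}
\label{sec:examples}

We apply the test to two families of kernels. In both, $b$ is any function
as in Assumption \ref{assum:kernel} (i).

\subsection{Mollified power laws}

Let $\Phi(r)=(1+r)^\gamma$ with $-2<\gamma<2$. Condition $(\Phi1)$ holds for
$\gamma\le0$, and $(\Phi2)$ holds for $\gamma>0$. Every ancient solution is
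therefore a Maxwellian, but the reason differs in the two cases. For
$\gamma>0$, energy placed at any height comes down in bounded mean time. For
$\gamma\le0$ it can stay high for arbitrarily long, but its arrival is then
spread over a longer and longer period.

\subsection{Logarithmic kernels}

Let $\Phi(r)=\log^\alpha(e+r)$ with $\alpha\in\R$. Non-Maxwellian eternal
solutions exist if and only if
\[
 \tfrac12<\alpha\le1 .
\]
By \eqref{eq:ex2} and \eqref{eq:ex3}, the excess energy of the solution
constructed above concentrates, as $t\to-\infty$, on the set
$\{v:|\Theta(X(v))+t|\le1\}$. For $b\equiv1$ we have $m=\frac12$, and as
$x\to\infty$,
\[
 \Theta(x)\sim\frac{2^{1+\alpha}}{1-\alpha}\,x^{1-\alpha}
 \quad\mbox{if }\alpha<1,\qquad
 \Theta(x)\sim4\log x\quad\mbox{if }\alpha=1 .
\]
Thus for $\frac12<\alpha<1$, the excess is carried by velocities for which
$\log|v|$ is of order $|t|^{1/(1-\alpha)}$. Since \eqref{eq:test} only
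involves large $r$, the conjecture also fails for kernels which coincide
with the Maxwell kernel $\Phi\equiv1$ on an arbitrarily long interval
$[0,r_0]$.

\appendix

\section{Appendix}

We prove Proposition \ref{prop:H}. The arguments are adapted from the usual
proof of the entropy identity, see Lu \cite{Lu}, and from the compactness of
the gain term, due to Lions \cite{Lions}.

For a density $f$, write $F:=f(v)f(v_*)$ and $F':=f(v')f(v'_*)$. The measure
\[
 d\Lambda:=\Phi(|z|)\,b(\hat z\cdot\sigma)\,d\sigma\,dv\,dv_*
\]
is invariant under the involution $(v,v_*,\sigma)\mapsto(v',v'_*,\hat z)$.
Set
\[
 D(f):=\int\big(\sqrt F-\sqrt{F'}\big)^2d\Lambda .
\]

Consider a family of nonnegative functions which is bounded in $L^p$ and in
$L^1(\br{v}^2dv)$. For small $\rho>0$ we have
$f|\log f|\le C(f^{1+\rho}+f^{1-\rho})$ and, by H\"older's inequality,
\[
 \int\br{v}^\kappa f^{1\pm\rho}
 \le\Big(\int\br{v}^2f\Big)^{\kappa/2}\Big(\int f^{1\pm\rho/\delta}\Big)^{\delta}
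 \le C .
\]
Consequently, on such a family,
\begin{equation}\label{eq:LlogL}
 \int\br{v}^\kappa f|\log f|\,dv\le C,
\end{equation}
and the functions $f\log f$ are uniformly integrable and tight. So $H$ is
bounded on the family and, by Vitali's theorem, continuous for the $L^1$
norm.

\vspace{2mm}

\noindent{\bf Proof of Proposition \ref{prop:H}.}
(i) It remains to prove monotonicity. We show that
\begin{equation}\label{eq:Hthm}
 H(f_s)-H(f_t)\ge\int_s^tD(f_r)\,dr,\qquad s\le t .
\end{equation}
Let $G:=\br{v}^{-7}$, $\eps\in(0,\frac12)$ and $\tilde f:=f+\eps G$. Define
$\tilde F$ and $\tilde F'$ accordingly, and let $W:=\br{v}^2+\br{v_*}^2$. At
each of the four velocities $v,v_*,v',v'_*$, we have
\begin{equation}\label{eq:loglower}
 -\log\tilde f\le\log(1/\eps)+C\log W .
\end{equation}
Moreover $\tilde F\log^+\tilde F'\le\tilde F\log^+\tilde F+\tilde F'$ and
$\Phi(|z|)\le CW^{\kappa/2}$. Together with \eqref{eq:LlogL}, these bounds
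show that $\int\tilde F\,|\log\tilde f(u)|\,d\Lambda\le C_\eps$ for each
$u\in\{v,v_*,v',v'_*\}$, uniformly in time.

For a.e. $v$, the map $t\mapsto f_t(v)$ has an absolutely continuous version
with derivative $Q(f_t)(v)$. The above integrability allows us to apply the
chain rule, Fubini's theorem and the symmetries of $\Lambda$. With
$\Delta:=\tilde F-F$, we obtain
\begin{align*}
 H(\tilde f_s)-H(\tilde f_t)
 &=\frac14\int_s^t\!\!\int(F-F')\log\frac{\tilde F}{\tilde F'}\,d\Lambda\,dr\\
 &=\frac14\int_s^t\!\!\int(\tilde F-\tilde F')\log\frac{\tilde F}{\tilde F'}
 \,d\Lambda\,dr
 -\frac12\int_s^t\!\!\int\Delta\log\frac{\tilde F}{\tilde F'}\,d\Lambda\,dr .
\end{align*}
We have $0\le\Delta\le\eps\,(f+G)(v)\,(f+G)(v_*)$. By \eqref{eq:LlogL} and
\eqref{eq:loglower},
\[
 \int\Delta\log\frac{\tilde F}{\tilde F'}\,d\Lambda
 \le\int\Delta\big(\log^+\tilde F+2\log(1/\eps)+C\log W\big)d\Lambda
 \le C\eps\log(1/\eps).
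\]
Since $(x-y)\log(x/y)\ge4(\sqrt x-\sqrt y)^2$, inequality \eqref{eq:Hthm}
follows from Fatou's lemma as $\eps\to0$.

(ii) By \eqref{eq:Hthm}, $\int_ID(f_r)\,dr<\infty$. We can thus find
$t_n'\le t_n$ such that $t_n-t_n'\to0$ and $D(f_{t_n'})\to0$. As
$t\mapsto f_t$ is Lipschitz, it is enough to prove that $h_n:=f_{t'_n}$ has
a subsequence converging in $L^1$ to a Maxwellian.

Let $F_n,F_n'$ correspond to $h_n$. Splitting according to whether
$|z|\le R$, and using the Cauchy--Schwarz inequality, we get
\[
 \|h_n-Q_0^+(h_n,h_n)\|\le\iiint|F_n-F_n'|\,d\sigma\,dv\,dv_*
 \le C_R\,D(h_n)^{1/2}+CR^{-2}.
\]
So the left-hand side tends to $0$. Let $h_n^R:=(h_n\wedge R)\1_{B_R}$. By
the $L^p$ and moment bounds,
\[
 \sup_n\big\|Q_0^+(h_n,h_n)-Q_0^+(h_n^R,h_n^R)\big\|
 \le2\sup_n\|h_n-h_n^R\|\longrightarrow0\qquad\mbox{as }R\to\infty .
\]
For the constant kernel in dimension three, the estimate of Bouchut and
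Desvillettes \cite{BD} reads
$\|\nabla Q_0^+(g,g)\|_{L^2}\le C\|\br{v}g\|_{L^2}^2$. For fixed $R$, the
functions $Q_0^+(h_n^R,h_n^R)$ are therefore bounded in $H^1$. They are
supported in $B_{2R}$, and so they are relatively compact in $L^1$. It
follows that $(h_n)$ is relatively compact in $L^1$.

A limit point is a probability density with mean zero and second moment at
most $3\theta$. By Fatou's lemma, it satisfies $F=F'$ a.e. Such a density is
a Maxwellian, by the classical characterization of equilibria (see
\cite[Chapter 3]{CIP}). The convergence of the entropy follows from the
continuity of $H$ noted above. \qed

\end{document}
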